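\documentclass[a4paper,12pt]{amsart}

\title{Spectral gaps and well connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{varthm}{}

\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
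\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\begin{abstract}
We prove that every infinite group with Kazhdan's property (T) has separation profile at least $n^{1/2+\epsilon}$ for some $\epsilon>0$, and that the fixed point property for $L^p$-spaces gives the bound $n^{1-1/p+\epsilon}$. We then show that a bounded degree graph with a linear $\ell^2$-isoperimetric inequality is either hyperbolic or has separation at least $n^{1/2+\epsilon}$. Hume and Mackay asked whether every finitely presented group with separation $o(n^{1/2})$ is hyperbolic; our result answers this for all groups with a spectral gap on $1$-cycles, whatever their Dehn function. Finally, we obtain a polynomial lower bound for non-hyperbolic finitely presented groups whose second Novikov--Shubin invariant is positive.
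\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Which properties of a group force its Cayley graph to contain finite subgraphs that are hard to cut? Non-amenability does not, as free groups show. Property (T) makes the finite \emph{quotients} of a group into expanders, but this says nothing directly about subgraphs.

In this paper we show that a spectral gap in dimension one does produce well connected subgraphs, of every size. We use this to bound the connectivity of Kazhdan groups from below, and to prove a connectivity criterion for hyperbolicity. Connectivity is measured by the following invariant of Benjamini, Schramm and Tim\'ar~\cite{BST}.

\begin{definition}
For a finite graph $\Gamma$, let $\cut(\Gamma)$ be the least number of vertices whose removal leaves only components with at most $\abs{\Gamma}/2$ vertices. The \textbf{separation profile} $\sep_X(n)$ of a graph $X$ is the largest value of $\cut(\Gamma)$ over subgraphs $\Gamma\subset X$ with at most $n$ vertices.
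\end{definition}

Write $f\lesssim g$ if $f(n)\leq Cg(Cn+C)+C$ for some $C$ and all $n$, and $f\simeq g$ if also $g\lesssim f$. A \textbf{regular map} is a Lipschitz map whose fibres have bounded cardinality. If there is a regular map $X\to Y$ between bounded degree graphs, then $\sep_X\lesssim\sep_Y$. So $\sep_G$ is defined up to $\simeq$ for a finitely generated group $G$, and it can only decrease on passing to a subgroup.

Hume and Mackay~\cite{HM} proved that a finitely presented group is virtually free or has separation $\gtrsim\log n$. They asked whether the profile $n^{1/2}$ of $\Z^2$ is a second threshold.

\begin{question}[{\cite[Question 1.5]{HM}}]\label{q:HM}
Is every finitely presented group with separation profile $o(n^{1/2})$ hyperbolic?
\end{question}

They answered this for groups with at most quadratic Dehn function. Their argument finds the required subgraphs in van Kampen diagrams, so its bound deteriorates as the Dehn function grows. Our arguments make no use of the Dehn function, and our first result does not even need a finite presentation.

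\begin{theorem}\label{thm:T}
If $G$ is an infinite group with property \textup{(T)}, then there is an $\epsilon>0$ such that $\sep_G(n)\gtrsim n^{1/2+\epsilon}$.
\end{theorem}

For hyperbolic Kazhdan groups, a lower bound $n^\epsilon$ follows from recent work of Hume--Mackay~\cite[Theorem 1.11]{HM25} and Bensaid--Genevois--Tessera~\cite{BGT}, which builds on the boundary at infinity; see also \cite{LLC}. For finitely presented Kazhdan groups in general, we know of no earlier bound better than $\log n$.

Minor-excluded graphs~\cite{AST} and $\HH^3$~\cite{BST} have separation $\lesssim n^{1/2}$, and $\HH^2\times\R$ has separation $\simeq(n\log n)^{1/2}$~\cite{HMT22}. This gives the following.

\begin{corollary}
An infinite Kazhdan group admits no regular map to $\HH^3$, to $\HH^2\times\R$, or to a bounded degree graph which excludes a finite minor. A group with separation $\lesssim n^{1/2}$ has no infinite Kazhdan subgroup.
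\end{corollary}

A group has \textbf{property $FL^p$} if each of its affine isometric actions on an $L^p$-space has a fixed point~\cite{BFGM}. Kazhdan groups are finitely generated and have $FL^2$~\cite[Theorems 1.3.1 and 2.12.4]{BHV}, so Theorem~\ref{thm:T} is the case $p=2$ of the next result, proved in Section~\ref{sec:FLp}.

\begin{theorem}\label{thm:FLp}
Let $1<p<\infty$. If $G$ is an infinite finitely generated group with property $FL^p$, then there is an $\epsilon>0$ such that
\[
\sep_G(n)\gtrsim n^{1-\frac1p+\epsilon}.
\]
\end{theorem}

Thus every infinite group with separation $\lesssim n^{1-1/p}$ acts on an $L^p$-space without a fixed point. Bourdon and Pajot~\cite{BP} constructed such actions for non-elementary hyperbolic groups, whenever $p$ exceeds the conformal dimension $Q$ of the boundary. These groups have separation $\lesssim n^{1-1/p}$ for all $p>Q$~\cite{HMT22}, so Theorem~\ref{thm:FLp} extends that conclusion from hyperbolic groups to all finitely generated groups.

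We now return to Question~\ref{q:HM}. Given a graph $X$ and an integer $M\geq3$, let $X_M$ be the $2$-complex with one $2$-cell for each embedded cycle in $X$ of length at most $M$. All chains have real coefficients.

\begin{definition}\label{def:iso}
A connected graph $X$ of bounded degree satisfies a \textbf{linear $\ell^2$-isoperimetric inequality} if there are $M$ and $K$ such that every finitely supported $1$-cycle $\gamma$ is the boundary of a $2$-chain $z$ in $X_M$, possibly of infinite support, with $\norm{z}_2\leq K\norm{\gamma}_2$.
\end{definition}

With $\ell^1$-norms and finite chains, this condition characterises hyperbolic groups~\cite{Ger,Min}; see~\cite{KN} for a related link between expansion and hyperbolicity. The $\ell^2$ condition is a spectral gap. When $X_M$ is simply connected, it says that $0$ is not an accumulation point of the spectrum of the Laplacian $\partial d$ on $1$-chains. It holds for free groups, for hyperbolic surface groups, and for all infinite Kazhdan groups (Lemma~\ref{lem:exact}), hyperbolic or not.

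\begin{theorem}\label{thm:gap}
Let $X$ be a connected graph of bounded degree which satisfies a linear $\ell^2$-isoperimetric inequality. Then either $X$ is hyperbolic, or $\sep_X(n)\gtrsim n^{1/2+\epsilon}$ for some $\epsilon>0$.

In particular, a finitely generated group with such a Cayley graph and with separation $\lesssim n^{1/2}$ is hyperbolic.
\end{theorem}

The proof is in Section~\ref{sec:gap}. The example of $\Z^2$ shows that the gain in the exponent is lost without the spectral gap.

When the spectrum does accumulate at $0$, the rate of accumulation is measured by the second Novikov--Shubin invariant $\alpha_2(G)$~\cite[Chapter 2]{Luck}. Any polynomial rate still yields a polynomial bound.

\begin{theorem}\label{thm:NS}
Let $G$ be a finitely presented group which is not hyperbolic, and suppose that $0<a<\alpha_2(G)$. For every $\alpha<a/(3a+6)$ there are infinitely many $n$ with $\sep_G(n)\geq n^\alpha$.

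In particular, a finitely presented group with $\alpha_2(G)>0$ and separation $n^{o(1)}$ is hyperbolic.
\end{theorem}

We do not settle Question~\ref{q:HM} in general. What remains open is the case in which the spectrum accumulates at $0$.

All of these results come from one construction (Section~\ref{sec:cuts}). A cut of a finite subgraph defines a $1$-cochain, which fails to be a cocycle only on $2$-cells that stick out of the subgraph. We add these cells to the subgraph, cut again, and repeat. If the separation profile is small, we obtain many small cochains whose coboundaries have disjoint supports. A fixed square-summable $2$-chain pairs almost trivially with most of these coboundaries, and this is incompatible with a spectral gap. Growing a graph in response to its own cuts is reminiscent of the cut-matching game of Khandekar, Rao and Vazirani~\cite{KRV}.

\section{Cutting a graph many times}\label{sec:cuts}

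In this section we prove the criterion from which our lower bounds follow.

Throughout, $X$ is an infinite connected simple graph with degrees at most $\Delta$, and $M\geq 3$ is an integer. Let $V$, $E$ and $F$ be the sets of vertices, edges and $2$-cells of $X_M$, and orient each edge and $2$-cell. We regard real functions on these sets both as chains and as cochains, with the usual pairing $\ip{\cdot}{\cdot}$. The boundary operator is $\partial$ and its transpose is $d$; both are bounded on every $\ell^q$. We identify an oriented path with its $1$-chain, so that $\ip{df}{\gamma}=f(y)-f(x)$ if $\gamma$ runs from $x$ to $y$. Distances between edges or $2$-cells are distances between their vertex sets.

\begin{lemma}\label{lem:cuts}
There is a constant $C_0=C_0(\Delta,M)$ with the following property. Let $T\subset Y\subset V$ be finite sets with $\abs{T}\geq2$, and let $k,m,N$ be positive integers with
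\[
\Delta\,\sep_X(N)\,(1+\log_2N)\leq k\qquad\text{and}\qquad \abs{Y}+C_0km\leq N.
\]
Then there are functions $f_i:Y\to\{0,1\}$ and $\omega_i:E\to\{-1,0,1\}$, for $1\leq i\leq m$, such that:
\begin{enumerate}
\item[(a)] $f_i$ takes each of its two values on at least $\abs{T}/4$ points of $T$;
\item[(b)] $\abs{\supp\omega_i}\leq k$, and $\omega_i=df_i$ on edges with both ends in $Y$;
\item[(c)] for every $1<q<\infty$ and every $z\in\ell^q(F)$,
\[
\sum_{i=1}^m\ip{\abs{d\omega_i}}{\abs{z}}^q\leq M^q(C_0k)^{q-1}\norm{z}_q^q.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
First consider any set $Y'\supset Y$ with $\abs{Y'}\leq N$, and the subgraph it induces. As long as some component contains more than half of $T$, remove an optimal cut-set from that component. Each step at least halves the size of such a component, so there are at most $1+\log_2N$ steps. The set $S$ of removed vertices therefore has at most $k/\Delta$ elements.

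Partition $Y'$ into the components of $Y'\setminus S$ and the singletons of $S$. Each part contains at most half of $T$. Collecting parts one at a time until they contain a quarter of $T$, we obtain a set containing between a quarter and three quarters of $T$. Let $f:Y'\to\{0,1\}$ be its indicator function. Every edge of $Y'$ on which $df\neq0$ meets $S$, so there are at most $k$ of them.

Now we define sets $Y=Y_1\subset Y_2\subset\cdots$ inductively. Given $Y_i$, let $f_i$ be the function just constructed for $Y'=Y_i$. Let $\omega_i$ equal $df_i$ on edges with both ends in $Y_i$, and $0$ on all other edges. Obtain $Y_{i+1}$ from $Y_i$ by adding the vertices of every $2$-cell in $\supp d\omega_i$.

Each edge lies on a bounded number of $2$-cells. So for a suitable $C_0$ we have $\abs{\supp d\omega_i}\leq C_0k$ and $\abs{Y_{i+1}}\leq\abs{Y_i}+C_0k$, and the construction can be carried out $m$ times. Restricting each $f_i$ to $Y$, we have (a) and (b).

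The cochain $d\omega_j$ vanishes on every $2$-cell whose vertices all lie in $Y_j$. If $i<j$, this includes every cell of $\supp d\omega_i$. Hence the sets $\supp d\omega_i$ are pairwise disjoint. As $\abs{d\omega_i}\leq M$, H\"older's inequality gives
\[
\ip{\abs{d\omega_i}}{\abs{z}}^q\leq M^q(C_0k)^{q-1}\sum_{\sigma\in\supp d\omega_i}\abs{z(\sigma)}^q,
\]
and summing over $i$ proves (c).
\end{proof}

To apply the lemma we need many vertices, joined to a base point by short paths. Each path should be homologous, through a $2$-chain of small norm, to a $1$-chain that a given small cut is unlikely to detect.

\begin{proposition}\label{prop:criterion}
Let $1<q<\infty$, $o\in V$ and $C_1\geq1$. Suppose that for every sufficiently large integer $k$ there is a set $T\subset V$ with $2\leq\abs{T}\leq C_1k^q$, and for each $x\in T$ a path $\gamma_x$ from $o$ to $x$, a $2$-chain $z_x$ and a $1$-chain $v_x$, such that:
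\begin{enumerate}
\item[(i)] $\gamma_x-\partial z_x-v_x$ does not depend on $x$;
\item[(ii)] the length of $\gamma_x$ and the norm $\norm{z_x}_q$ are at most $C_1\log k$;
\item[(iii)] for every $\omega:E\to\{-1,0,1\}$ with $\abs{\supp\omega}\leq k$,
\[
\frac1{\abs{T}}\sum_{x\in T}\abs{\ip{\omega}{v_x}}\leq\frac1{16}.
\]
\end{enumerate}
Then for every $\alpha<1/q$ we have $\sep_X(n)\geq n^\alpha$ for all large $n$.
\end{proposition}

\begin{proof}
Fix $\beta>0$ with $\alpha<\beta<1/q$, and suppose that $n$ is large and $\sep_X(n)<n^\alpha$. Put $k=\lfloor n^\beta\rfloor$, take $T$ as in the hypothesis, and let $Y$ be the set of vertices of the paths $\gamma_x$. Let
\[
m=1+\big\lfloor(8MC_1\log k)^q(C_0k)^{q-1}\big\rfloor.
\]
Then $\abs{Y}+C_0km=O(k^q\log^qk)$, which is at most $n$. Also $\Delta n^\alpha(1+\log_2n)\leq k$. So Lemma~\ref{lem:cuts} applies with $N=n$.

For $x,y\in T$, properties (b) and (i) give
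\[
f_i(x)-f_i(y)=\ip{\omega_i}{\gamma_x-\gamma_y}
=\ip{d\omega_i}{z_x-z_y}+\ip{\omega_i}{v_x-v_y}.
\]
Take absolute values and average over $(x,y)\in T^2$. By (a), the left side averages to at least $3/8$. By (iii), the last term contributes at most $1/8$. Therefore
\[
\frac1{\abs{T}}\sum_{x\in T}\abs{\ip{d\omega_i}{z_x}}\geq\frac18
\qquad\text{for each } i.
\]
By Jensen's inequality, (c) and (ii),
\[
\frac{m}{8^q}\leq\frac1{\abs{T}}\sum_{x\in T}\sum_{i=1}^m\abs{\ip{d\omega_i}{z_x}}^q\leq M^q(C_0k)^{q-1}(C_1\log k)^q.
\]
This contradicts the choice of $m$.
\end{proof}

\section{Fixed point properties}\label{sec:FLp}

Here we prove our bound for groups with $FL^p$, and with it Theorem~\ref{thm:T}.

\begin{varthm}[Theorem~\ref{thm:FLp}.]
Let $1<p<\infty$. If $G$ is an infinite finitely generated group with property $FL^p$, then $\sep_G(n)\gtrsim n^{1-1/p+\epsilon}$ for some $\epsilon>0$.
\end{varthm}

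Let $X$ be the Cayley graph of $G$ for a finite symmetric generating set $A$ with $1\notin A$, and let $1/p+1/q=1$. The group acts on chains in $X_M$ by signed permutations which commute with $\partial$. The fixed point property is used only to show that for some $M$ the sequence
\begin{equation}\label{eq:exact}
\ell^q(F)\xrightarrow{\ \partial\ }\ell^q(E)\xrightarrow{\ \partial\ }\ell^q(V)\longrightarrow0
\end{equation}
is exact. The theorem follows at once from the next two statements.

\begin{lemma}\label{lem:exact}
If $G$ is infinite and has $FL^p$, then \eqref{eq:exact} is exact for some $M$.
\end{lemma}

\begin{proposition}\label{prop:exact}
If \eqref{eq:exact} is exact, then $\sep_G(n)\gtrsim n^{1/q+\epsilon}$ for some $\epsilon>0$.
\end{proposition}

The lemma is a standard limiting argument, of the kind used by Shalom~\cite{Sha} to show that Kazhdan groups are quotients of finitely presented Kazhdan groups.

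\begin{proof}[Proof of Lemma~\ref{lem:exact}]
Let $\pi$ be the right regular representation on $\ell^p(G)$. For a word $w$ in $A$, let $\gamma_w$ be the path from $1$ labelled by $w$. For $\omega\in\ell^p(E)$ define $b_\omega(w)\in\ell^p(G)$ by
\[
b_\omega(w)(g)=\ip{\omega}{g\gamma_w}.
\]
Then $b_\omega(ww')=b_\omega(w)+\pi(w)b_\omega(w')$, and $b_{df}(w)=\pi(w)f-f$.

If $\omega$ is in the closure of $d\ell^p(V)$, then $b_\omega$ vanishes on relations, so it is a cocycle on $G$. By $FL^p$ it is a coboundary, that is, $\omega\in d\ell^p(V)$. Thus $d:\ell^p(V)\to\ell^p(E)$ has closed range. It is injective as $G$ is infinite, so by duality $\partial:\ell^q(E)\to\ell^q(V)$ is onto.

We claim that for some $M$ and $K$, every $\omega\in\ell^p(E)$ satisfies
\begin{equation}\label{eq:expansion}
\inf_{f\in\ell^p(V)}\norm{\omega-df}_p\leq K\norm{d\omega}_p,
\end{equation}
where $d\omega$ is computed in $X_M$. If not, then for each $j\geq3$ there is an $\omega_j$ at distance $1$ from $d\ell^p(V)$, with $\norm{\omega_j}_p\leq2$ and $\norm{d\omega_j}_p\leq1/j$ in $X_j$. If $w$ is a relation, then the chain $\gamma_w$ is a fixed finite sum of embedded cycles, so $\norm{b_{\omega_j}(w)}_p\to0$. Hence the sequence $(b_{\omega_j})$ defines a cocycle on $G$ with values in an ultrapower of $\ell^p(G)$. This ultrapower is an $L^p$-space~\cite{Hei}. (If one prefers separable spaces, pass to the closed invariant sublattice generated by the cocycle.) By $FL^p$ the cocycle is a coboundary. So there are $f_j\in\ell^p(V)$ with $\norm{\omega_j-df_j}_p\to0$ along the ultrafilter, a contradiction.

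Finally, let $\gamma\in\ell^q(E)$ satisfy $\partial\gamma=0$. By \eqref{eq:expansion} we have $\abs{\ip{\omega}{\gamma}}\leq K\norm{\gamma}_q\norm{d\omega}_p$ for all $\omega\in\ell^p(E)$. The Hahn--Banach theorem gives $z\in\ell^q(F)$ with $\partial z=\gamma$ and $\norm{z}_q\leq K\norm{\gamma}_q$.
\end{proof}

The gain of $\epsilon$ in Proposition~\ref{prop:exact} comes from solving the relevant equations with exponential decay. We do this by conjugating with a weight, following Combes and Thomas~\cite{CT}.

\begin{lemma}\label{lem:decay}
If \eqref{eq:exact} is exact, then there are $r\in(1,q)$, a chain $\theta\in\ell^r(E)$, and chains $z_a\in\ell^r(F)$ for $a\in A$, such that
\[
\gamma_a+a\theta-\theta=\partial z_a\qquad\text{for all }a\in A.
\]
\end{lemma}

\begin{proof}
By the open mapping theorem there is a $K\geq1$ such that every $y\in\ell^q(V)$, and every cycle $y\in\ell^q(E)$, is the boundary of a chain of norm at most $K\norm{y}_q$.

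For $\tau>0$, let $W$ be multiplication by the function $e^{\tau\dist(1,\cdot)}$ on cells of each dimension, and put $\partial'=W\partial W^{-1}$. Then $\partial'\partial'=0$. Incident cells have distances from $1$ which differ by at most $M$. So we may fix $\tau$ small enough that $\norm{\partial'-\partial}\leq\eta:=1/(6K)$ on $\ell^q$ in both degrees. We check that \eqref{eq:exact} remains exact with $\partial'$ in place of $\partial$.

Given $y\in\ell^q(V)$, choose $u$ with $\partial u=y$ and $\norm{u}_q\leq K\norm{y}_q$. Then $\norm{y-\partial'u}_q\leq\norm{y}_q/6$. Iterating and summing shows that $\partial'$ is onto.

Next let $y\in\ell^q(E)$ with $\partial'y=0$, so that $\norm{\partial y}_q\leq\eta\norm{y}_q$. Choose $u$ with $\partial u=\partial y$ and $\norm{u}_q\leq K\eta\norm{y}_q$. Then choose $z$ with $\partial z=y-u$ and $\norm{z}_q\leq2K\norm{y}_q$. The chain
\[
y-\partial'z=u+(\partial-\partial')z
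\]
lies in $\ker\partial'$ and has norm at most $3K\eta\norm{y}_q=\norm{y}_q/2$. Iterating again shows that $y$ is in the image of $\partial'$.

Hence there is a $\theta$ with $W\theta\in\ell^q(E)$ and $\partial\theta=-\one_{\{1\}}$. For $a\in A$, the chain $y_a=\gamma_a+a\theta-\theta$ is a cycle with $Wy_a\in\ell^q(E)$. So $y_a=\partial z_a$ for some $z_a$ with $Wz_a\in\ell^q(F)$. Since balls grow at most exponentially, the function $e^{-\tau\dist(1,\cdot)}$ lies in $\ell^s$ for all large $s$. By H\"older's inequality, $\theta$ and all the $z_a$ lie in $\ell^r$ when $r<q$ is close enough to $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
We verify the hypotheses of Proposition~\ref{prop:criterion}, with $o=1$ and with the exponent $r<q$ given by Lemma~\ref{lem:decay}.

As $\partial:\ell^q(E)\to\ell^q(V)$ is onto, we have $\norm{f}_p\leq C\norm{df}_p$ for all $f\in\ell^p(V)$. Applied to indicator functions of balls, this shows that $G$ has exponential growth. So for large $k$ we may choose a set $T$ of
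\[
\big\lceil(32k\norm{\theta}_r)^r\big\rceil
\]
elements inside a ball of radius $O(\log k)$ about $1$. For $x\in T$, take a geodesic word $a_1\cdots a_t$ representing $x$, let $\gamma_x$ be the corresponding path, and put
\[
z_x=\sum_{j=1}^ta_1\cdots a_{j-1}z_{a_j},\qquad v_x=-x\theta.
\]
The sum for $\partial z_x$ telescopes, giving $\gamma_x-\partial z_x-v_x=\theta$. This is (i), and (ii) follows from the triangle inequality.

For (iii), let $\omega:E\to\{-1,0,1\}$ be supported on at most $k$ edges. The stabiliser of an edge has order at most $2$, so
\[
\Big(\sum_{x\in G}\abs{\ip{\omega}{x\theta}}^r\Big)^{1/r}
\leq\sum_{e\in\supp\omega}\Big(\sum_{x\in G}\abs{\ip{e}{x\theta}}^r\Big)^{1/r}
\leq2k\norm{\theta}_r.
\]
The average of $\abs{\ip{\omega}{v_x}}$ over $T$ is therefore at most $2k\norm{\theta}_r\abs{T}^{-1/r}\leq1/16$. Proposition~\ref{prop:criterion} now applies to any $\alpha\in(1/q,1/r)$.
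\end{proof}

\begin{remark}
The exponent in Proposition~\ref{prop:exact} cannot be improved. Let $G$ be a cocompact lattice in the isometry group of $\HH^m$, with $m\geq3$. For $p<m-1$ the $L^p$-cohomology of $\HH^m$ vanishes in degree one and is Hausdorff in degree two~\cite{Pan}, so \eqref{eq:exact} is exact. On the other hand $\sep_G(n)\simeq n^{1-1/(m-1)}$~\cite{BST}.
\end{remark}

\section{Spectral gap and hyperbolicity}\label{sec:gap}

In this section $X$ need not have any symmetry.

\begin{varthm}[Theorem~\ref{thm:gap}.]
Let $X$ be a connected graph of bounded degree which satisfies a linear $\ell^2$-isoperimetric inequality. Then either $X$ is hyperbolic, or $\sep_X(n)\gtrsim n^{1/2+\epsilon}$ for some $\epsilon>0$.
\end{varthm}

The sequence \eqref{eq:exact} may now be far from exact, because $X$ may carry many harmonic functions of finite energy. We use the failure of hyperbolicity to find a direction at infinity along which every finite energy function has a limit, and we show that balls have exponentially large capacity relative to this direction. This supplies the set $T$ for Proposition~\ref{prop:criterion}. The language is that of free currents in electrical networks~\cite[Chapter 9]{LP}. The geometric input is the following result.

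\begin{proposition}[{Hume--Mackay \cite[Proposition 5.1]{HM}}]\label{prop:cycles}
A connected graph which is not hyperbolic contains arbitrarily long embedded cycles $c$ such that $\dist_X(x,y)\geq\frac1{18}\dist_c(x,y)$ for all $x,y\in c$.
\end{proposition}

Let $M$ and $K$ be as in Definition~\ref{def:iso}. If $\gamma$ is a finitely supported cycle and $z$ is the filling given by that definition, then $\norm{\gamma}_2^2=\ip{d\gamma}{z}$. Hence
\begin{equation}\label{eq:gap}
\norm{\gamma}_2\leq K\norm{d\gamma}_2\qquad\text{for every finitely supported $1$-cycle }\gamma.
\end{equation}
This is the only form of the hypothesis that we use. Below, $C$ and $\tau$ denote positive constants which depend only on $\Delta$, $M$ and $K$, and which may change from one statement to the next.

Let $\cZ\subset\ell^2(E)$ be the closure of the space of finitely supported cycles, and let $\cD$ be the space of functions $g:V\to\R$ with $dg\in\ell^2(E)$. Then $\cZ^\perp=d\cD$. Write $P$ for the orthogonal projection onto $d\cD$.

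The operator $L=\partial d$ on $\ell^2(E)$ vanishes on $d\cD$, and by \eqref{eq:gap} it is at least $K^{-2}$ on $\cZ$. Fix $b>K^{-2}$, depending only on $\Delta$, $M$ and $K$, with $b\geq\norm{L}$. Put $R=I-L/b$ and $\kappa=1-K^{-2}/b\in(0,1)$. Then
\begin{equation}\label{eq:approx}
\norm{R^j-P}\leq\kappa^j\qquad\text{for all }j\geq0.
\end{equation}

\begin{lemma}\label{lem:local}
For every edge $e$ and every set $U$ of edges,
\begin{equation}\label{eq:local}
\norm{\one_U\,Pe}_2\leq C\exp(-\tau\dist(e,U)).
\end{equation}
Moreover, there is a $q\in(1,2)$ such that for every path $\gamma$ of length $t$ there is a $2$-chain $z$ with $\gamma=\partial z+P\gamma$ and $\norm{z}_q\leq Ct$.
\end{lemma}

\begin{proof}
The chain $R^je$ is supported on edges within distance $jM$ of $e$. So if $\dist(e,U)>jM$, then $\norm{\one_UPe}_2\leq\kappa^j$ by \eqref{eq:approx}. This proves \eqref{eq:local}.

By linearity it is enough to prove the second claim for a single edge $e$. Let
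\[
z=\frac1b\sum_{j\geq0}dR^je.
\]
As $dP=0$, we have $\norm{dR^je}_2\leq\sqrt b\,\kappa^j$. The series therefore converges in $\ell^2$, and $\partial z=\sum_j(R^j-R^{j+1})e=e-Pe$. The chain $dR^je$ is supported on at most $C^{j+1}$ cells, so
\[
\norm{dR^je}_q\leq C^{(j+1)(1/q-1/2)}\sqrt b\,\kappa^j.
\]
This is summable in $j$ when $q<2$ is close enough to $2$.
\end{proof}

Next we pass to a limit of the cycles in Proposition~\ref{prop:cycles}.

\begin{lemma}\label{lem:line}
Suppose that $X$ is not hyperbolic. Then there is a connected graph $X'$ with degrees at most $\Delta$, satisfying \eqref{eq:gap} and $\sep_{X'}\leq\sep_X$, which contains a bi-infinite path $(y_t)_{t\in\Z}$ with the following properties. We have $\dist(y_s,y_t)\geq\abs{s-t}/18$ for all $s,t$, and the edges $e_t$ from $y_t$ to $y_{t+1}$ satisfy
\begin{equation}\label{eq:sumzero}
\sum_{t\in\Z}\ip{Pe_t}{u}=0\qquad\text{for every edge $u$ of $X'$.}
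\end{equation}
Here $P$ is the projection for $X'$, and the sum converges absolutely.
\end{lemma}

\begin{proof}
Take cycles $c_n$ from Proposition~\ref{prop:cycles} whose lengths $l_n$ tend to infinity. Label the consecutive oriented edges of $c_n$ as $e^n_t$, for integers $t\in(-l_n/2,l_n/2]$, and let $o_n$ be the initial vertex of $e^n_0$. Degrees are bounded, so along a subsequence the pointed graphs $(X,o_n)$, together with these labelled edges, converge locally to a connected graph $X'$ with a bi-infinite path $(e_t)$. (If $X$ is a Cayley graph, then $X'=X$.)

Every ball in $X'$ is isomorphic to a ball in $X$. This gives the degree bound, the inequality $\sep_{X'}\leq\sep_X$, and the lower bound on distances along the path. It also gives \eqref{eq:gap}, which involves only the $2$-cells meeting the support of $\gamma$.

Fix an oriented edge $u$ of $X'$, and let $u^n$ be the corresponding edge of $X$, for large $n$. For fixed $j$ and $t$ we have $\ip{R^je^n_t}{u^n}=\ip{R^je_t}{u}$ once $n$ is large. So \eqref{eq:approx} shows that $\ip{Pe^n_t}{u^n}\to\ip{Pe_t}{u}$. By \eqref{eq:local}, these terms are bounded in absolute value by $C_u\exp(-\tau\abs{t}/18)$, where $C_u$ does not depend on $n$ or $t$. Finally $\sum_tPe^n_t=Pc_n=0$, because $c_n$ is a cycle. Now \eqref{eq:sumzero} follows by dominated convergence.
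\end{proof}

For the rest of this section we assume that $X$ is not hyperbolic. It suffices to bound $\sep_{X'}$ from below, so we replace $X$ by $X'$. Put $o=y_0$, and let $B_r$ be the closed ball of radius $r$ about $o$. By \eqref{eq:sumzero} we can define $1$-chains, edge by edge, by
\[
\theta_t=\sum_{s\geq t}Pe_s=-\sum_{s<t}Pe_s.
\]
The first formula shows that $\theta_t$ is small far from the forward ray, and the second that it is small far from the backward ray. Since the two rays diverge, $\theta_t$ is concentrated near $y_t$.

\begin{lemma}\label{lem:tail}
Let $t\in\Z$ and $r\geq0$, and let $U$ be the set of edges at distance at least $r$ from $y_t$. Then $\norm{\one_U\theta_t}_2\leq C\exp(-\tau r)$.
\end{lemma}

\begin{proof}
After relabelling we may take $t=0$. For an edge $u$, let $\rho^+(u)$ and $\rho^-(u)$ be its distances to the rays $\{y_s:s\geq0\}$ and $\{y_s:s\leq0\}$. If these are realised at $y_s$ and $y_{s'}$ respectively, then $s\leq s-s'\leq18(\rho^+(u)+\rho^-(u)+1)$. Hence
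\[
\dist(u,o)\leq\rho^+(u)+s\leq37\max\{\rho^+(u),\rho^-(u)\}+18.
\]
Let $U^+$ be the set of $u\in U$ with $\rho^+(u)\geq\rho^-(u)$. For $u\in U^+$ and any $s\geq0$ we have $\dist(u,e_s)\geq\rho^+(u)$, and so
\begin{align*}
r&\leq\dist(u,o)\leq37\dist(u,e_s)+18,\\
s/18&\leq\dist(o,y_s)\leq\dist(o,u)+\dist(u,e_s)+2\leq38\dist(u,e_s)+20.
\end{align*}
Thus $\dist(U^+,e_s)\geq(r+s)/721-1$. Summing \eqref{eq:local} over $s\geq0$, and using the first formula for $\theta_0$, gives the required bound on $U^+$. The second formula gives the bound on $U\setminus U^+$ in the same way.
\end{proof}

\begin{lemma}\label{lem:capacity}
For every $g\in\cD$ the limit $\hat g=\lim_{t\to+\infty}g(y_t)$ exists, and
\begin{equation}\label{eq:hat}
\hat g=g(o)+\ip{dg}{\theta_0}.
\end{equation}
If $g\geq0$ and $\hat g=0$, then for every integer $r\geq0$,
\begin{equation}\label{eq:capacity}
\min_{B_r}g\leq C\exp(-\tau r)\norm{dg}_2.
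\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tail} the chains $\theta_t$ are bounded in $\ell^2(E)$, and they tend weakly to $0$ as $t\to+\infty$. For $t>0$ we have $\theta_0-\theta_t=P(e_0+\cdots+e_{t-1})$. As $P\,dg=dg$,
\[
g(y_t)-g(o)=\ip{dg}{\theta_0-\theta_t}\longrightarrow\ip{dg}{\theta_0}.
\]
This proves \eqref{eq:hat}. It also shows that $\theta_0$ is a weak limit of elements of $d\cD$, so $\theta_0\in d\cD$.

For \eqref{eq:capacity}, put $\mu=\min_{B_r}g$ and $h=\min\{g,\mu\}$. Then $\abs{dh}\leq\abs{dg}$ and $\hat h=0$. Since $h=\mu$ on $B_r$, the cochain $dh$ is supported on edges at distance at least $r$ from $o$. Applying \eqref{eq:hat} to $h$ gives $\mu=-\ip{dh}{\theta_0}$, and we conclude by Lemma~\ref{lem:tail}.
\end{proof}

We can now choose the set $T$, one point at a time.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $q\in(1,2)$ be given by Lemma~\ref{lem:local}. We verify the hypotheses of Proposition~\ref{prop:criterion} for this $q$.

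For each vertex $x$, choose a geodesic $\gamma_x$ from $o$ to $x$. Let $z_x$ be the $2$-chain given by Lemma~\ref{lem:local}, and put
\[
v_x=P\gamma_x-\theta_0\in d\cD.
\]
Then $\gamma_x-\partial z_x-v_x=\theta_0$, which is condition (i). For $x\in B_r$ we have $\norm{z_x}_q\leq Cr$ and $\norm{v_x}_2\leq r+C$. By \eqref{eq:hat},
\begin{equation}\label{eq:kernel}
\ip{dg}{v_x}=g(x)-\hat g\qquad\text{for all }g\in\cD.
\end{equation}
Taking $g=\one_{\{x\}}$ shows that $\norm{v_x}_2^2\geq1/\Delta$. Write $v_x=dg_x$, where $g_x\in\cD$ is normalised so that $\hat g_x=0$. By \eqref{eq:kernel}, $\ip{v_x}{v_y}=g_x(y)$ for all vertices $x$ and $y$.

Given a large integer $k$, let $J=\lceil k^q\rceil$ and $r=\lceil(3/\tau)\log J\rceil$, with $\tau$ as in \eqref{eq:capacity}. Put $x_1=o$, and suppose that $x_1,\ldots,x_j\in B_r$ have been chosen, where $j<J$. The function $g=\sum_{i\leq j}\abs{g_{x_i}}$ is non-negative, has limit $\hat g=0$, and satisfies $\norm{dg}_2\leq J(r+C)$. By \eqref{eq:capacity} there is a vertex $x_{j+1}\in B_r$ with
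\begin{equation}\label{eq:orth}
\sum_{i\leq j}\abs{\ip{v_{x_i}}{v_{x_{j+1}}}}=g(x_{j+1})\leq\frac{CJ(r+C)}{J^3}\leq\frac1J.
\end{equation}
As $1/J<1/\Delta$, this vertex differs from $x_1,\ldots,x_j$. Let $T=\{x_1,\ldots,x_J\}$. Condition (ii) holds because $r=O(\log k)$.

The Gram matrix of $(v_x)_{x\in T}$ has diagonal entries at most $(r+C)^2$. By \eqref{eq:orth}, the absolute values of its off-diagonal entries sum to at most $2$. So its operator norm is at most $(r+C)^2+2$. If $\omega:E\to\{-1,0,1\}$ is supported on at most $k$ edges, it follows that
\[
\Big(\frac1J\sum_{x\in T}\abs{\ip{\omega}{v_x}}\Big)^2\leq\frac1J\sum_{x\in T}\ip{\omega}{v_x}^2\leq\frac{\big((r+C)^2+2\big)k}{J}.
\]
The right side is $O(k^{1-q}\log^2k)$, so (iii) holds for large $k$. Proposition~\ref{prop:criterion} now applies to any $\alpha\in(1/2,1/q)$.
\end{proof}

\section{Polynomial spectral decay}\label{sec:NS}

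We finish with the case in which there may be spectrum near zero, but not too much of it.

\begin{varthm}[Theorem~\ref{thm:NS}.]
Let $G$ be a finitely presented group which is not hyperbolic, and suppose that $0<a<\alpha_2(G)$. For every $\alpha<a/(3a+6)$ there are infinitely many $n$ with $\sep_G(n)\geq n^\alpha$.
\end{varthm}

Let $X$ be a Cayley graph of $G$, and choose $M$ so that $X_M$ is simply connected. Let $\Pi_\lambda$ be the spectral projection of $L=\partial d$ on $\ell^2(E)$ for the interval $(0,\lambda^2]$. The invariant $\alpha_2(G)$ is the exponent with which the von Neumann trace of $\Pi_\lambda$ decays as $\lambda\to0$. That trace is a positive combination of the numbers $\norm{\Pi_\lambda e}_2^2$, one for each orbit of edges. So the hypothesis provides a constant $C$ with
\begin{equation}\label{eq:NS}
\norm{\Pi_\lambda e}_2^2\leq C\lambda^a\qquad\text{for all }e\in E\text{ and }\lambda>0,
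\end{equation}
and this is all we use.

Here we cut the long cycles of Proposition~\ref{prop:cycles} directly. A cut crosses a cycle zero times in total, when counted with signs, so we first isolate a piece of the cut for which the count is not zero.

\begin{lemma}\label{lem:piece}
Let $c$ be a cycle of length $l$ as in Proposition~\ref{prop:cycles}. Let $f$ be a $\{0,1\}$-valued function on the vertices of $c$ which takes each value at least $l/4$ times. Suppose that $\omega:E\to\{-1,0,1\}$ agrees with $df$ on $c$, and that $\abs{\supp\omega}\leq l/(200M)$. Then there is a set $U\subset\supp\omega$ such that $\Omega=\one_U\omega$ satisfies
\[
\abs{\ip{\Omega}{c}}\geq1\qquad\text{and}\qquad\abs{d\Omega}\leq\abs{d\omega}\ \text{ on every $2$-cell.}
\]
\end{lemma}

\begin{proof}
Consider the equivalence relation on $\supp\omega$ generated by lying on a common $2$-cell. If $U$ is an equivalence class, then on each $2$-cell $d(\one_U\omega)$ equals either $0$ or $d\omega$. It remains to find a class for which the integer $\ip{\one_U\omega}{c}$ is not zero.

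The vertices of a class $U$ form a set of diameter at most $M\abs{U}$. So the edges of $U$ which lie on $c$ are contained in an arc $I_U\subset c$ of length at most $36M\abs{U}$. If $\ip{\one_U\omega}{c}=0$, then the restriction of $\one_U\omega$ to $c$ is the coboundary of a function supported on the interior vertices of $I_U$. If this happened for every class, $f$ would be constant outside a set of at most $36M\abs{\supp\omega}<l/4$ vertices, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NS}]
We may assume that $\alpha>0$. Let $c$ be a cycle from Proposition~\ref{prop:cycles} of large length $l$, and put $k=\lfloor l/(200M)\rfloor$. By \eqref{eq:NS} we have $\norm{\Pi_\lambda c}_2\leq l\sqrt{C\lambda^a}$. Choose $\lambda=(4Cl^3)^{-1/a}$, so that
\[
\sqrt k\,\norm{\Pi_\lambda c}_2\leq\tfrac12.
\]
Since $X_M$ is simply connected, $c$ is a boundary, and so it is orthogonal to $\ker L$. Thus $c-\Pi_\lambda c$ lies in the spectral subspace for $(\lambda^2,\infty)$. The $2$-chain $z=dL^{-1}(c-\Pi_\lambda c)$ satisfies
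\[
c=\Pi_\lambda c+\partial z\qquad\text{and}\qquad\norm{z}_2^2\leq l/\lambda^2.
\]

Let $m=1+\lfloor4M^2C_0kl/\lambda^2\rfloor$ and $N=l+C_0km$. Then $N=O(l^{3+6/a})$. Suppose that $\sep_X(N)<N^\alpha$. As $\alpha(3+6/a)<1$ and $l$ is large, we have $\Delta\sep_X(N)(1+\log_2N)\leq k$. So Lemma~\ref{lem:cuts} applies, with $T=Y$ the vertex set of $c$.

Apply Lemma~\ref{lem:piece} to each of the resulting cochains $\omega_i$, obtaining $\Omega_i$ with $\norm{\Omega_i}_2\leq\sqrt k$. Then
\[
1\leq\abs{\ip{\Omega_i}{c}}\leq\abs{\ip{\Omega_i}{\Pi_\lambda c}}+\abs{\ip{d\Omega_i}{z}}\leq\tfrac12+\ip{\abs{d\omega_i}}{\abs{z}}.
\]
By Lemma~\ref{lem:cuts}(c) with $q=2$, we obtain $m/4\leq M^2C_0kl/\lambda^2$, which contradicts the choice of $m$. Hence $\sep_X(N)\geq N^\alpha$. Since $N\geq l$ and $l$ can be arbitrarily large, the theorem follows.
\end{proof}

\end{document}
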